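# $\mathbb Z/2$ harmonic forms as limits of solutions to the massive Vafa–Witten equations

Claude

*Autonomous unpublished manuscript*

ABSTRACT: Let $\nu$ be a nondegenerate $\mathbb Z/2$ harmonic 1-form on a closed, oriented Riemannian 3-manifold $Y$, with transverse zeros away from its branch locus. This paper proves that, for every non-zero mass and every $SO(3)$ bundle over $Y$, the form $\nu$ is the renormalized limit of a divergent sequence of solutions to the massive Vafa–Witten equations on $S^1\times Y$. For a generic metric on $Y$, the transversality hypothesis can be dropped. On the product of a flat torus and a surface of genus greater than 1, every $\mathbb Z/2$ harmonic self-dual 2-form is such a limit, again for every non-zero mass.

## 1. Introduction

Let $X$ be a closed, oriented Riemannian 4-manifold and $P$ a principal $SO(3)$ bundle. The massive Vafa–Witten equations for a connection $A$ and an $\mathrm{ad}(P)$-valued self-dual 2-form $\omega$ are

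$$F_A^+-\tfrac12[\omega;\omega]-m\omega=0,\qquad d_A\omega=0. \tag{1.1}$$

The real number $m$ is the mass, and $m=0$ gives the equations of [VW]. On $S^1\times Y$ they reduce to equations for a connection and an $\mathrm{ad}(P)$-valued 1-form on $Y$:

$$*\big(F_A-\tfrac12[a\wedge a]\big)=ma,\qquad d_Aa=0,\qquad d_A^*a=0. \tag{1.2}$$

Taubes [T2, Theorem 1.2 and Remark 3] proved that if $\|\omega_n\|_{L^2}\to\infty$ along a sequence of solutions to (1.1), then a subsequence of $\omega_n/\|\omega_n\|_{L^2}$ converges to a *$\mathbb Z/2$ harmonic self-dual 2-form*. This is a closed self-dual form $\nu$ with values in a Euclidean line bundle $\mathcal I$, defined off a closed, nowhere dense set $Z$, whose norm extends continuously with zero locus $Z$.

This paper concerns the converse. Call a form $\nu$ of $L^2$ norm 1 an **$m$-limit on $P$** if there are smooth solutions on $P$ with

$$\|\omega_n\|_{L^2}\to\infty\quad\text{and}\quad \|\omega_n\|_{L^2}^{-2}\langle\omega_n\otimes\omega_n\rangle\to\nu\otimes\nu\ \text{ in }L^1 .$$

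Use the same term for 1-forms and (1.2). The tensor $\nu\otimes\nu$ determines the data, so a subsequence then converges to $\nu$ in the sense of [T2]. A diagonal argument shows that the set of $m$-limits is closed under $L^1$ convergence of $\nu\otimes\nu$.

For $m\ne0$, limits of reducible solutions are studied in [T1]. As far as I know, the only earlier examples in which $\mathcal I$ does not extend over $Z$ are those of Taubes in [T3]. There $X=S^1\times S^1\times\Sigma$, the mass is small, and $\nu$ comes from a quadratic differential on $\Sigma$ with simple zeros and integral periods.

A *nondegenerate $\mathbb Z/2$ harmonic 1-form* on $Y$, in the sense of Donaldson [D], consists of the following:

- a non-empty smooth link $Z$;
- a Euclidean line bundle $\mathcal I$ on $Y^\circ=Y\setminus Z$ with holonomy $-1$ on each meridian;
- a closed and coclosed $\mathcal I$-valued 1-form $\nu$ which, in normal coordinates $(t,z)$ along $Z$, is $df$ with

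$$f=\mathrm{Re}\big(B(t)z^{3/2}\big)+O(|z|^{5/2}),\qquad B\text{ smooth and nowhere zero}. \tag{1.3}$$

The zeros of $\nu$ in $Y^\circ$ are its *ordinary zeros*. The form is *transverse* if $\nabla\nu$ is invertible at each of them.

**Theorem 1.** *Let $Y$ be a closed, connected, oriented Riemannian 3-manifold. Every transverse, nondegenerate $\mathbb Z/2$ harmonic 1-form of norm 1 is an $m$-limit on $P$, for every $m\neq0$ and every principal $SO(3)$ bundle $P\to Y$. The corresponding self-dual 2-form on $S^1\times Y$ is therefore a limit of solutions to (1.1) for every non-zero mass.*

On the manifolds of [T3], this gives a complete converse to the compactness theorem.

**Theorem 2.** *Let $X$ be the product of a flat 2-torus and a closed, oriented Riemannian surface of genus greater than 1. For every $m\ne0$, every $\mathbb Z/2$ harmonic self-dual 2-form of norm 1 on $X$ is an $m$-limit on the product $SU(2)$ bundle.*

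**Corollary 3.** *For a residual set of metrics on $Y$, Theorem 1 holds for all nondegenerate forms, transverse or not.*

The hypothesis of Theorem 1 persists under small changes of the metric [D]. It holds for some metric on every $Y$ with $b_1(Y)>0$, by [CHY] and [Ch]. Theorem 1 is false for $m=0$, because on $S^1\times S^2$ all massless solutions of (1.2) are abelian and their limits are ordinary harmonic forms. Three cases remain open here: singular or degenerate branch loci in general, non-transverse forms for special metrics, and 4-manifolds without a circle symmetry.

The singular solutions used below generalize those of [T3]. They are smoothed with the model solution of [MSWW], as in [T3] and in Parker's work [P1], [P2]. Three further ingredients make the general case work.

- A weighted estimate near $Z$ allows a crude approximate solution to be used, with no product structure and no bound on $m$.
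- The mass term removes the zero modes that would otherwise sit at the ordinary zeros.
- The remaining obstruction is not inverted. It is essentially the gradient of a function on a torus, so it vanishes somewhere. Variational reductions of this sort are classical; see for example [ACE].

The sections are as follows.

1. *Introduction*
2. *The singular limit data and singular solutions*
3. *Approximate solutions*
4. *The perturbation problem and its linear operator*
5. *Solving the equations up to a finite dimensional obstruction*
6. *Removing the obstruction*

*Appendix*

### a) Notation and conventions

The Lie algebra is $\mathbb R^3$ with the cross product. Repeated indices are summed. The $L^2$ norm is $\|\cdot\|$ and the $L^p$ norm is $\|\cdot\|_p$. The function $\chi$ is a fixed cut-off, equal to 1 on $(-\infty,\frac12]$ and to 0 on $[1,\infty)$.

The parameter $r$ is always taken sufficiently large, and

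$$\delta=r^{-2/3},\qquad \beta=\tfrac9{20}.$$

Constants $C$ may depend on $Y$, $\nu$, $m$ and $P$. They do not depend on $r$ or on the parameter $\xi$ of Section 2c.

### b) Dimensional reduction

If $(A,a)$ obeys (1.2), then $A$ and $\omega=\frac1{\sqrt2}(dx_0\wedge a+*a)$ obey (1.1) on $\mathbb R\times Y$ with mass $m/\sqrt2$; see [T3, (1.9)]. This is a local statement, so it applies to any 4-manifold that fibers over $Y$ locally as a Riemannian product.

### c) A remark on [T3]

The proof in [T3] inverts the linearized operator, using the eigenvalue bound in its Proposition 6.2. However, for any solution on $S^1\times\Sigma$, differentiation along the circle gives the element $(\iota_{\partial_t}F_A,\nabla_ta)$ of the kernel of that operator. (The gauge condition for it follows from (1.2).) This element is non-zero for the solutions in question, because $F_A$ has a $dt$ component. So that proposition cannot hold as stated. It is not used here, and the argument below gives an independent proof of the main theorem of [T3].

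## 2. The singular limit data and singular solutions

Fix $m\neq0$, the bundle $P$, and a form $(Z,\mathcal I,\nu)$ as in Theorem 1. Denote the metric by $g$.

### a) Coordinates near $Z$

The Laplacian of the remainder in (1.3) is $O(|z|^{1/2})$, with scale-invariant bounds on its derivatives. Interior estimates on balls of radius $|z|/2$ then bound the $k$'th derivatives of the remainder by $C|z|^{5/2-k}$.

Put $\zeta=(\frac32B)^{2/3}z=se^{i\vartheta}$. This coordinate is defined up to a cube root of unity. The flat metric $g_0=dt^2+|d\zeta|^2$ and the $\mathcal I$-valued forms $\varpi_1+i\varpi_2=\zeta^{1/2}d\zeta$ are well defined on a tube $U=\{s<s_0\}$. Reparametrize $t$ so that $g=\lambda(t)^2g_0$ at the points of $Z$. If $s_0$ is small, then on $U$

$$|\nu|\ge C^{-1}s^{1/2},\qquad|\nabla^k(\nu-\varpi_1)|\le Cs^{3/2-k}\quad(k=0,1). \tag{2.1}$$

The meridian holonomy has two consequences. First, any section $f$ of $\mathcal I$ obeys

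$$\int f^2\le Cs^2\int|df|^2\quad\text{on each meridian circle of radius }s. \tag{2.2}$$

Second, $H^*(U\setminus Z;\mathcal I)=0$. Hence $H^*(Y^\circ;\mathcal I)$ agrees with its compactly supported version, and $H^1$ is dual to $H^2$. Let $N$ be their common dimension.

### b) Periods

Let $V_0=\mathcal I\oplus\mathcal I\oplus\mathbb R$ over $Y^\circ$, with flat connection $A_\flat$ and frame $e_1,e_2,e_3$. The first two frame vectors are $\mathcal I$-valued. Put $\sigma=e_1$. Extend $V_0$ over $Z$ by declaring $e_3$ and the following sections to be a smooth frame:

$$\hat e_1=\cos\tfrac\vartheta2\,e_1-\sin\tfrac\vartheta2\,e_2,\qquad \hat e_2=\sin\tfrac\vartheta2\,e_1+\cos\tfrac\vartheta2\,e_2 .$$

A *signed loop* is an oriented circle $\Gamma\subset Y^\circ$ with a trivialization of $\mathcal I$ along it. It has a Thom form $\tau$, which is a closed $\mathcal I$-valued 2-form supported in a solid torus about $\Gamma$. On that solid torus, $\sigma^\perp$ can be tensored with a line bundle whose connection is trivialized near the boundary and has curvature $2\pi in\tau$. This *$n$-fold twist* adds $2\pi n\tau\sigma$ to the curvature and $n\,\mathrm{PD}[\Gamma]$ to $w_2$.

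Every class in $H_1(Y;\mathbb Z/2)$ contains a signed loop, since a meridian can be added to any loop. Choose disjoint signed loops $\Gamma_0,\dots,\Gamma_N$ such that $w_2(V_0)+\mathrm{PD}[\Gamma_0]=w_2(P)$ and $[\tau_1],\dots,[\tau_N]$ is a basis of $H^2(Y^\circ;\mathcal I)$. Indices $i,j$ run from 1 to $N$ in what follows. Put $\eta_j=*\tau_j$, and choose closed, compactly supported $\mathcal I$-valued 1-forms $h_i$ with

$$\langle h_i,\eta_j\rangle_{L^2}=\int h_i\wedge\tau_j=\delta_{ij}.$$

Shrink $U$ so that its closure misses the supports of all these forms.

Call $r>0$ *admissible* if $rm[*\nu]$ lies in

$$\Lambda=2\pi[\tau_0]+4\pi\textstyle\sum_j\mathbb Z[\tau_j].$$

The class $[\tau_0]$ is a rational combination of the $[\tau_j]$. So if one admissible $r$ exists, then there are arbitrarily large ones.

**Lemma 2.1.** *Let $c$ be a smooth, closed, square integrable $\mathcal I$-valued 1-form on $Y^\circ$. Then $c=0$ in each of the following cases:*

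- *$*c$ is exact.*
- *$*c$ is closed and $\langle c,\eta_j\rangle_{L^2}=0$ for all $j$.*

***Proof.*** Write $c=\xi_ih_i+df$. By (2.2), $f/s$ is square integrable near $Z$. Multiplying $f$ by $1-\chi(s/\ell)$ and letting $\ell\to0$ shows that $\int df\wedge*c=0$. Thus $\|c\|^2=\xi_i\int h_i\wedge*c$. The integrals vanish in the first case, and $\xi=0$ in the second. ∎

The next lemma uses Donaldson's deformation theorem [D, Theorem 1.1]; for the dependence on parameters see also [S, Theorems 1.1 and 1.2]. The statement needed is this:

*For each pair $(g',\kappa)$ of a metric and a class near $(g,[\nu])$, a unique link near $Z$ is the branch locus of a nondegenerate form in the class $\kappa$. The link, the form and the expansion (1.3) vary continuously. With the metric fixed, the link moves by a $C^1$ family of diffeomorphisms, and the pulled back form is a $C^1$ function of $\kappa$ with values in $L^2$.*

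In particular, transversality is an open condition.

**Lemma 2.2.** *There are transverse, nondegenerate forms $\nu'$ for the metric $g$ that have admissible values of $r$, with $\nu'\otimes\nu'$ arbitrarily close to $\nu\otimes\nu$ in $L^1$.*

***Proof.*** Let $\nu_\kappa$ be Donaldson's family for the fixed metric. Its derivative $\dot\nu$ at $[\nu]$, in a direction $\dot\kappa$, is a closed and coclosed form on $Y^\circ$ in the class $\dot\kappa$. It is square integrable, because the motion of the link contributes a Lie derivative of $\nu$, which is $O(s^{-1/2})$. If $[*\dot\nu]=0$, then Lemma 2.1 gives $\dot\kappa=0$. So $\kappa\mapsto m[*\nu_\kappa]$ is a local diffeomorphism from $H^1$ to $H^2$. The lemma follows because $\bigcup_{r>0}r^{-1}\Lambda$ is dense in $H^2$. ∎

From here through Section 6a, assume that $r$ is admissible for $\nu$.

### c) A torus of singular solutions

By admissibility there are integers $n_j$ and an $\mathcal I$-valued 1-form $\alpha$ with

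$$rm*\nu=2\pi\tau_0+4\pi n_j\tau_j+r\,d\alpha .$$

On $U$, take $\alpha$ to be the primitive of $m*\nu$ given by radial integration from $Z$. There it is independent of $r$, and $|\nabla^k\alpha|\le Cs^{3/2-k}$ for $k=0,1$.

Twist $(V_0,A_\flat)$ once along $\Gamma_0$ and $2n_j$ times along $\Gamma_j$, and add $r\alpha\sigma$ to the connection. The new bundle has $w_2=w_2(P)$, so it is isomorphic to $\mathrm{ad}(P)$. The new connection $A_\infty$ on $Y^\circ$ makes $\sigma$ parallel and has curvature $rm*\nu\,\sigma$. Therefore

$$(A_\infty+\xi_ih_i\sigma,\ r\nu\sigma),\qquad\xi\in\mathbb R^N, \tag{2.3}$$

solves (1.2) on $Y^\circ$.

Choose an integer $M\geq1$ such that the classes $M[h_i]$ are integral. If $\xi\in2\pi M\mathbb Z^N$, then $\xi_ih_i$ is the differential of a section of the circle bundle $\mathcal I/2\pi\mathbb Z$ that vanishes on $U$. Rotation about $\sigma$ through this angle is a gauge transformation. It translates the family (2.3) by $\xi$, it fixes $\sigma$, and it is the identity on $U$.

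## 3. Approximate solutions

### a) The model on $\mathbb C$

There is a radial function $w$ on $\mathbb C\setminus0$ with these properties:

- $\Delta w=\frac12s\sinh2w$, where $\Delta=4\partial_\zeta\partial_{\bar\zeta}$.
- $\mathsf f=w-\frac12\ln s$ is smooth on $\mathbb C$.
- $w$ and its first two derivatives decay faster than any exponential as $s\to\infty$.

This is the fiducial solution of [MSWW]; it is also a rescaling of the function in [T3, Lemma 3.3]. Define

$$A^1=A_\flat+(*dw)\,e_3,\qquad a^1=\cosh w\;\varpi_1e_1+\sinh w\;\varpi_2e_2. \tag{3.1}$$

Since $*\varpi_1=\varpi_2$, substitution shows that this pair obeys $F_A=\frac12[a\wedge a]$ and $d_Aa=d_A^*a=0$. It is smooth at the origin. Indeed, $\nabla\hat e_1=(*d\mathsf f)\hat e_2$, and the $\hat e_1,\hat e_2$ components of $a^1$ are the real and imaginary parts of $\frac12(e^{\mathsf f}\zeta\,d\zeta+e^{-\mathsf f}d\bar\zeta)$.

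Let $(A^r,a^r)$ be the pull-back of (3.1) by $\zeta\mapsto\zeta/\delta$, regarded as a $t$-independent pair on $U$. Its tail $\mathfrak t=(A^r,a^r)-(A_\flat,r\varpi_1\sigma)$ obeys

$$|\nabla^k\mathfrak t|\le C\delta^{-1-k}e^{-2s/\delta}\qquad(s\ge\delta/2,\ k=0,1). \tag{3.2}$$

### b) The glued pair

Put $\mathfrak n=r(\alpha\sigma,(\nu-\varpi_1)\sigma)$, so that $|\nabla^k\mathfrak n|\le Crs^{3/2-k}$ for $k=0,1$. Define $(A,a)$ to be (2.3) outside $U$, and on $U$ to be

$$(A_\flat,r\varpi_1\sigma)+\chi(s/s_0)\,\mathfrak t+(1-\chi(s/\delta))\,\mathfrak n .$$

This is a smooth pair on $Y$. The connection is written $A_\xi$ when its dependence on $\xi$ matters. The error is

$$G=\big(*d_Aa,\ *(F_A-\tfrac12[a\wedge a])-ma,\ d_A^*a,\ 0\big).$$

Let $\varrho$ be a smooth function on $Y$ that equals $(\delta^2+s^2)^{1/2}$ on $U$, lies between $C^{-1}$ and $C$ elsewhere, and has $|d\varrho|\le C$. On $Y^\circ$, write any $\mathrm{ad}(P)$-valued object as $\psi=\psi^0+\psi^\perp$. The *neutral* part $\psi^0$ is along $\sigma$, and the *charged* part $\psi^\perp$ is orthogonal to $\sigma$.

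Let $\Omega$ be the union of balls of a fixed small radius about the ordinary zeros, chosen so that the doubled balls $2\Omega$ are disjoint from each other and from $U$. Let $\chi_\Omega$ be a cut-off supported in $\Omega$ and equal to 1 on $\frac12\Omega$.

**Lemma 3.1.** *The error $G$ vanishes outside $U$ and obeys $|G|\le C\delta^{-1}e^{-s/\delta}$. In particular, $\|\varrho^\beta G\|\le C\delta^\beta$. If $R$ is any component of $F_A$, $\nabla_Aa$ or $[a\wedge a]$, then outside $\frac18\Omega$,*

$$r\varrho^{1/2}|\psi^\perp|+\varrho\,|[R,\psi]|\le C\big(|[a,\psi]|+\varrho^{-1}|\psi|\big). \tag{3.3}$$

***Proof.*** Consider first the region $s\le\delta$. The model solves the massless equations for $g_0$, with $|a^r|\le C\delta^{-1}$ and $|\nabla a^r|\le C\delta^{-2}$. The mass term and the change of metric contribute at most $C(|a^r|+s|\nabla a^r|)\le C\delta^{-1}$ to $G$. The cut-off version of $\mathfrak n$ is $O(1)$ with derivative $O(\delta^{-1})$, so it also contributes $O(\delta^{-1})$. Here $R=O(\delta^{-2})$ and $r\varrho^{1/2}\le C\varrho^{-1}$, which gives (3.3).

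Where $\delta\le s\le s_0/2$, the pair is the exact solution (2.3) plus $\mathfrak t$. Both $(A_\flat,r\varpi_1\sigma)$ and its sum with $\mathfrak t$ solve the massless equations for $g_0$. So each term of $G$ contains a factor of $\mathfrak t$ and arises from the mass, from $\mathfrak n$, or from the change of metric. Thus

$$|G|\le C(1+rs^{3/2})|\mathfrak t|+Cs(|\nabla\mathfrak t|+|\mathfrak t|^2).$$

Since $rs^{3/2}=(s/\delta)^{3/2}$, the required bound follows from (3.2). Where $s\ge s_0/2$, it follows from (3.2) alone.

Finally, outside $\{s<\delta\}$ one has $a=r\nu\sigma+O(\varrho^{-1})$, and $R$ is a neutral term of size $O(r\varrho^{-1/2})$ plus a term of size $O(\varrho^{-2})$. As $|\nu|\ge C^{-1}\varrho^{1/2}$ there outside $\frac18\Omega$, this gives (3.3). ∎

## 4. The perturbation problem and its linear operator

### a) The equations to be solved

For a section $p$ of $\mathrm{ad}(P)$, consider the gauge invariant functional

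$$W(A,a,p)=\int_Y\langle a\wedge F_A\rangle-\tfrac16\langle a\wedge[a\wedge a]\rangle+\int_Y\Big(\langle p,d_A^*a\rangle-\tfrac m2|a|^2\Big).$$

Its gradient is

$$\mathcal G=\big(*d_Aa-[a,p],\ \ *(F_A-\tfrac12[a\wedge a])-ma+d_Ap,\ \ d_A^*a\big).$$

At a critical point, $(A,a)$ solves (1.2). To see this, put $\mathcal A=A+ia$. The first two components of $\mathcal G=0$ say that $i\,\overline{*F_{\mathcal A}}+d_{\mathcal A}(ip)=ima$. Take the real $L^2$ product with $d_{\mathcal A}(ip)$. The curvature term vanishes by the Bianchi identity, and the right side vanishes since $d_A^*a=0$. Hence $d_Ap$ and $[a,p]$ are zero.

Now let $(A_\xi,a)$ be the glued pair. Put $S^*q=(d_Aq,[a,q],0)$, and let $S$ be the adjoint operator. The unknowns are a vector $\mu\in\mathbb R^N$ and $\psi=(b,c,p,q)$, where $b,c$ are $\mathrm{ad}(P)$-valued 1-forms and $p,q$ are sections of $\mathrm{ad}(P)$. The equations are

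$$\mathcal G(A_\xi+b,a+c,p)+S^*q+\mu_j\eta_j\sigma=0,\qquad S(b,c)=0,\qquad\langle b,\eta_j\sigma\rangle_{L^2}=0, \tag{4.1}$$

with $\eta_j\sigma$ placed in the first slot. They can be written as

$$\hat{\mathcal L}(\psi,\mu)=-(G+\psi\#\psi,\,0),\qquad \hat{\mathcal L}(\psi,\mu)=\big(\mathcal L\psi+\mu_j\eta_j\sigma,\ \langle b,\eta_j\sigma\rangle_{L^2}\big). \tag{4.2}$$

Here $\#$ is a fixed bilinear bundle map built from Lie brackets, and $\mathcal L\psi=\mathcal D\psi-m(0,c,0,0)$. In terms of $u=b+ic$ and $v=q+ip$,

$$\mathcal D(u,v)=\big(i\,\overline{*d_{\mathcal A}u}+d_{\mathcal A}v,\ d_{\mathcal A}^*u\big). \tag{4.3}$$

Up to the signs of $p$ and $q$, this is the operator in [T3, (4.4)–(4.6)]. It has the form $\gamma_k\nabla_k+\gamma_k'[a_k,\cdot\,]$, with six parallel, antisymmetric, anticommuting endomorphisms of square $-1$. Consequently

$$\|\mathcal D\psi\|^2=\|\nabla_A\psi\|^2+\|[a,\psi]\|^2+\langle\psi,\mathcal R\psi\rangle_{L^2}, \tag{4.4}$$

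where $\mathcal R\psi$ is a combination, with bounded coefficients, of $\psi$ and the brackets $[R,\psi]$ from Lemma 3.1. The operator $\hat{\mathcal L}$ is self-adjoint on $L^2\oplus\mathbb R^N$, with domain $L^2_1\oplus\mathbb R^N$ and discrete spectrum.

The goal of this section is the following estimate, which is proved in Section 4e.

**Proposition 4.1.** *The operator $\hat{\mathcal L}$ is invertible. If $\hat{\mathcal L}(\psi,\mu)=(f,0)$, then*
$$\|\varrho^{-\beta}\psi\|+|\mu|\le C\|\varrho^\beta f\|.$$

### b) Estimates from the Weitzenböck formula

Put $Y'=Y\setminus\frac14\Omega$. Let $\theta\in[0,1]$, and apply (4.4) to $\varrho^\theta\psi$ times a cut-off that is 0 on $\frac18\Omega$ and 1 on $Y'$. By (3.3) and the Cauchy–Schwarz inequality,

$$\|\varrho^\theta\nabla_A\psi\|_{L^2(Y')}+\|\varrho^\theta[a,\psi]\|_{L^2(Y')}\le C\big(\|\varrho^\theta\mathcal L\psi\|+\|\varrho^{\theta-1}\psi\|\big). \tag{4.5}$$

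On $2\Omega$, the operator $\mathcal L$ preserves the neutral and charged parts, and on the neutral part it is an elliptic operator independent of $r$ and $\xi$. Combine this with (3.3) and the case $\theta=1$ of (4.5). The result is that, for each compact $K\subset Y^\circ$,

$$\|\psi^0\|_{L^2_1(K)}+r\|\psi^\perp\|_{L^2(K\cap Y')}\le C_K\big(\|\varrho\,\mathcal L\psi\|+\|\psi\|\big). \tag{4.6}$$

### c) The estimate near $Z$

Let $\mathcal D_0=\gamma_t\nabla_t+\mathfrak D$ be the version of (4.3) for the metric $g_0$ and the model $(A^r,a^r)$. The operator $\mathfrak D$ acts on each normal plane. Write a section as $\phi=\phi'+\phi''$, where $\phi'$ consists of the $d\zeta$ and $d\bar\zeta$ components of $u$. Then $\mathfrak D$ interchanges the two types.

**Lemma 4.2.** *On $\mathbb C$, with $\varrho=(\delta^2+s^2)^{1/2}$, every compactly supported $\phi$ obeys*

$$\|\varrho^{-\beta}\phi'\|\le C\|\varrho^{1-\beta}\mathfrak D\phi'\|,\qquad\|\varrho^{-1}\phi''\|\le C\|\mathfrak D\phi''\|.$$

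This is proved in the Appendix.

**Lemma 4.3.** *For all $\psi=(u,v)$ on $Y$ and all $\ell\in(0,1]$,*

$$\|\varrho^{-\beta}\psi\|\le C\big(\ell^{1-\beta}\|\mathcal L\psi\|+\ell^{-\beta}\|\psi\|\big),\qquad\|\varrho^{-1}v\|\le C\big(\|\mathcal L\psi\|+\|\psi\|\big).$$

***Proof.*** It is enough to estimate $\phi=\chi(2s/s_0)\psi$. Identify the cotangent bundles of $g$ and $g_0$ by the positive symmetric isometry. On the support of $\phi$, the metric is $\lambda^2g_0+O(s)$, and $(A,a)$ differs from the model by a neutral term of size $O(r\varrho^{3/2})$. So (3.3) gives

$$|\lambda\mathcal D\phi-\mathcal D_0\phi|\le C\big(\varrho|\nabla_A\phi|+\varrho|[a,\phi]|+|\phi|\big).$$

The symmetric operators $\gamma_t\nabla_t$ and $\mathfrak D$ anticommute, so $\|\mathcal D_0\phi\|^2=\|\nabla_t\phi\|^2+\|\mathfrak D\phi\|^2$ in the metric $g_0$. Together with the case $\theta=1$ of (4.5), these two facts give

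$$\|\mathfrak D\phi\|\le C\big(\|\mathcal L\psi\|+\|\psi\|\big).$$

The bound on $v$ now follows by applying Lemma 4.2 on each normal plane. For the other bound, apply Lemma 4.2 to $\chi(\varrho/\ell)\phi$, which is supported where $\varrho\le\ell$:

$$\|\varrho^{-\beta}\chi(\varrho/\ell)\phi\|\le C\ell^{1-\beta}\big(\|\mathfrak D\phi\|+\ell^{-1}\|\phi\|\big).$$

The rest of $\phi$ is supported where $\varrho\ge\ell/2$, and there the bound is immediate. ∎

### d) The estimate near the ordinary zeros

The charged low modes of $\mathcal D$ at a zero are those of Witten's deformed de Rham complex [W]. Related modes appear in the spectral flow computations of [T1]. The next lemma shows that the mass keeps their eigenvalues away from 0.

**Lemma 4.4.** *If $\psi$ is charged and supported in $\Omega$, then $\|\psi\|+r^{-1/2}\|\nabla_A\psi\|\le C\|\mathcal L\psi\|$.*

***Proof.*** Work in one ball, with normal coordinates $x$. There $|\mathcal R|\le Cr$, and transversality gives $|[a,\psi]|\ge C^{-1}r|x||\psi|$. So (4.4) implies

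$$\|\nabla_A\psi\|+r\||x|\psi\|\le C\big(\|\mathcal L\psi\|+r^{1/2}\|\psi\|\big). \tag{4.7}$$

It remains to bound $\|\psi\|$.

*Part 1: An identity.* On complexified charged sections, $\varepsilon=i[\sigma,\cdot\,]$ is a Hermitian involution. It commutes with $d_{\mathcal A}$ and $d_{\mathcal A}^*$, and it anticommutes with complex conjugation. Let $u_\pm$ be the components of $u$ in its eigenspaces. On these eigenspaces, $d_{\mathcal A}=d_A\pm r\nu\wedge$.

By (4.3), the symmetric map $E(u,v)=(\varepsilon u,-\varepsilon v)$ anticommutes with $\mathcal D$, so $\langle\mathcal D\psi,E\psi\rangle_{L^2}=0$. The mass term is $-\frac m2(u-\bar u,0)$, and the real product $\langle\bar u,\varepsilon u\rangle$ is zero. Therefore

$$\langle\mathcal L\psi,E\psi\rangle_{L^2}=-\tfrac m2\big(\|u_+\|^2-\|u_-\|^2\big). \tag{4.8}$$

*Part 2: Rescaling.* Suppose that $r_n\to\infty$, $\|\psi_n\|=1$ and $\|\mathcal L\psi_n\|\to0$. In radial gauge the connection form is $O(r|x|^2)$. Pass to the coordinates $y=r^{1/2}x$, rescaling $\psi_n$ to keep its norm. The connection forms then tend to zero locally, and $r\nu$ tends to $df$ with $f$ a nondegenerate harmonic quadratic form.

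By (4.7), a subsequence converges strongly in $L^2(\mathbb R^3)$. The limit $(u,v)$ has norm 1, its derivative and its product with $|y|$ are square integrable, and it is annihilated by the limit of (4.3). The limit connection is flat, so the two terms in the first entry of (4.3) are orthogonal. Hence $u_\pm$ and $v_\pm$ are $L^2$ harmonic for the differentials $d\pm df\wedge$.

By the harmonic oscillator computation in [W], the $L^2$ harmonic forms of $d+df\wedge$ occur only in degree equal to the index of $f$. Since $f$ is harmonic, one of $f,-f$ has index 1 and the other has index 2. So $v=0$, and one of $u_+,u_-$ is zero. The right side of (4.8) therefore tends to $\pm m/2\neq0$. The left side tends to 0, which is a contradiction. ∎

### e) Proof of Proposition 4.1

*Part 1: A uniform spectral gap.* The claim is that $\hat{\mathcal L}$ has no eigenvalue in $(-C^{-1},C^{-1})$. Otherwise there are $r_n\to\infty$, parameters $\xi_n$, and pairs $(\psi_n,\mu_n)$ of norm 1 with $\hat{\mathcal L}(\psi_n,\mu_n)\to0$. In particular, $\|\mathcal L\psi_n\|$ is bounded.

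By Lemma 4.3, the integral of $|\psi_n|^2$ over $\{\varrho<\ell\}$ is at most $C\ell^{2\beta}$. So no $L^2$ mass accumulates at $Z$. By (4.6), $\psi_n^\perp\to0$ on compact subsets of $Y^\circ\cap Y'$. The forms $\eta_j\sigma$ are neutral, so $\mathcal L(\chi_\Omega\psi_n^\perp)\to0$ as well, and Lemma 4.4 gives $\chi_\Omega\psi_n^\perp\to0$.

By (4.6) again, a subsequence of $(\psi_n^0,\mu_n)$ converges strongly to an $\mathcal I$-valued $(b,c,p,q)$ and a vector $\mu$, with total norm 1. The tail $\mathfrak t$ tends to zero on compact subsets of $Y^\circ$. So the limit is a smooth solution on $Y^\circ$ of

$$*dc+dq+\mu_j\eta_j=0,\qquad*db+dp=mc,\qquad d^*b=d^*c=0,\qquad\langle b,\eta_j\rangle_{L^2}=0 .$$

Lemma 4.3 also shows that $p/s$ and $q/s$ are square integrable near $Z$.

Applying $d^*$ shows that $p$ and $q$ are harmonic. With $\chi_\ell=1-\chi(s/\ell)$, it follows that $\|d(\chi_\ell p)\|=\|p\,d\chi_\ell\|\to0$. So $p$ is parallel, hence zero, and likewise $q=0$. Pairing the first equation with $h_i$ gives $\mu=0$. Now $c$ is closed and $*c=db/m$ is exact, so $c=0$ by Lemma 2.1. The second case of that lemma then gives $b=0$. This contradicts the normalization.

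*Part 2: The weights.* For $\Psi=(\psi,\mu)$, put $\|\Psi\|_\pm^2=\|\varrho^{\pm\beta}\psi\|^2+|\mu|^2$. These norms are dual to each other. Let $\Pi_k$ be the spectral projection of $\hat{\mathcal L}$ for the eigenvalues with absolute value in $[2^k,2^{k+1})$. By Part 1, only $k\ge-C$ occurs.

Lemma 4.3 with $\ell=\min(1,2^{-k})$ gives $\|\Pi_k\Psi\|_-\le C2^{k\beta}\|\Pi_k\Psi\|$. By duality, $\|\Pi_k\Psi\|\le C2^{k\beta}\|\Psi\|_+$. Hence

$$\|\hat{\mathcal L}^{-1}\Psi\|_-\le C\sum_{k\ge-C}2^{(2\beta-1)k}\,\|\Psi\|_+ .$$

The sum converges because $\beta<\frac12$. ∎

## 5. Solving the equations up to a finite dimensional obstruction

Introduce the following norms on $L^2$ and $L^2_1$ respectively:

$$\|f\|_{\mathbb L}=\|\varrho^\beta f\|+r^{1/2}\|\chi_\Omega f^\perp\|,\qquad\|\psi\|_{\mathbb H}=\|\mathcal L\psi\|_{\mathbb L}+\|\varrho^{-\beta}\psi\| .$$

Proposition 4.1 and Lemma 3.1 give

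$$\|\psi\|_{\mathbb H}+|\mu|\le C\|f\|_{\mathbb L}\ \text{ when }\ \hat{\mathcal L}(\psi,\mu)=(f,0),\qquad\text{and}\qquad\|G\|_{\mathbb L}\le Cr^{-3/10}. \tag{5.1}$$

**Proposition 5.1.** *For each $\xi\in\mathbb R^N$, the system (4.1) has a smooth solution $(\psi_\xi,\mu_\xi)$ with $\|\psi_\xi\|_{\mathbb H}\le Cr^{-3/10}$. It depends smoothly on $\xi$, and it is equivariant under the gauge transformations of Section 2c.*

The proof uses the following bounds.

**Lemma 5.2.** *$\|\psi\#\psi'\|_{\mathbb L}\le Cr^{1/4}\|\psi\|_{\mathbb H}\|\psi'\|_{\mathbb H}$ and $\|\psi\|_3\le Cr^{1/30}\|\psi\|_{\mathbb H}$.*

***Proof.*** Let $\|\psi\|_{\mathbb H}=\|\psi'\|_{\mathbb H}=1$. By (4.6), $\psi^\perp$ has $L^2$ norm at most $Cr^{-1}$ on the support of $d\chi_\Omega$. Thus $\|\mathcal L(\chi_\Omega\psi^\perp)\|\le Cr^{-1/2}$. Lemma 4.4 then bounds $\chi_\Omega\psi^\perp$ by $Cr^{-1/2}$ in $L^2$ and by $C$ in $L^2_1$. By (4.6), the Sobolev inequality for the pointwise norm, and interpolation,

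$$\|\psi^0\|_{L^6(\Omega)}\le C,\qquad\|\chi_\Omega\psi^\perp\|_3\le Cr^{-1/4}.$$

The charged part of a bracket has one neutral factor and one charged factor. Therefore $r^{1/2}\|\chi_\Omega(\psi\#\psi')^\perp\|\le Cr^{1/4}$.

Next, $\varrho\geq\delta$ gives $\|\varrho^{\beta-1}\psi\|\le\delta^{2\beta-1}=r^{1/15}$. Use (4.5) with $\theta=\beta$, and the $L^2_1$ bounds just obtained on $\frac12\Omega$, to see that $\|\nabla_A(\varrho^\beta\psi)\|\le Cr^{1/15}$. So $\|\varrho^\beta\psi\|_6\le Cr^{1/15}$. Hölder's inequality now gives

$$\|\varrho^{\beta/2}\psi\|_4^2\le\|\varrho^\beta\psi\|_6^{3/2}\|\varrho^{-\beta}\psi\|^{1/2}\le Cr^{1/10},\qquad\|\psi\|_3^2\le\|\varrho^\beta\psi\|_6\|\varrho^{-\beta}\psi\|\le Cr^{1/15}.$$

The first of these bounds $\|\varrho^\beta\psi\#\psi'\|$ by $Cr^{1/10}$, and the second is the $L^3$ bound. ∎

***Proof of Proposition 5.1.*** Send $\psi$ to the first component of $-\hat{\mathcal L}^{-1}(G+\psi\#\psi,0)$. By (5.1) and Lemma 5.2, there is a constant $C_1$ such that this map sends the $\mathbb H$-ball of radius $C_1r^{-3/10}$ into the ball of half that radius. Its Lipschitz constant there is at most $Cr^{1/4-3/10}=Cr^{-1/20}$. So it has a unique fixed point in the ball, and this solves (4.2).

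The solution is smooth by elliptic regularity, since the nonlinearity is quadratic and the dimension is 3. The linearization of (4.2) at the fixed point is invertible, so the implicit function theorem gives smooth dependence on $\xi$. Equivariance follows from uniqueness. ∎

## 6. Removing the obstruction

### a) The reduced functional

**Proposition 6.1.** *For every sufficiently large admissible $r$, there is a smooth solution $(A_r,a_r)$ of (1.2) on $P$ with $\|a_r-r\nu\sigma\|\le C$.*

***Proof.*** Write $\psi_\xi=(b,c,p,q)$ and $\mu=\mu_\xi$, and define

$$\mathsf W(\xi)=W(A_\xi+b,\ a+c,\ p).$$

By Proposition 5.1 and gauge invariance, $\mathsf W$ is a smooth function on the torus $\mathbb R^N/2\pi M\mathbb Z^N$. So it has a critical point. The three steps below show that $q$ and $\mu$ vanish there.

*Step 1: A Poincaré inequality.* On the shell $s_0/2<s<s_0$, the derivative $\nabla_A\sigma$ is exponentially small. There (2.2) controls $q^0$ and (3.3) controls $q^\perp$, so the $L^2$ norm of $q$ on the shell is at most $C\|S^*q\|$. The Poincaré and Sobolev inequalities for $|q|$ on $Y$ then give

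$$\|q\|_6\le C\|S^*q\|. \tag{6.1}$$

*Step 2: $q$ is small compared with $\mu$.* By gauge invariance, $\mathcal G(A_\xi+b,a+c,p)$ is orthogonal to $S^*q+\mathfrak e$, where $\mathfrak e=([b,q],[c,q],[p,q])$. So (4.1) gives

$$\langle S^*q+\mu_j\eta_j\sigma,\ S^*q+\mathfrak e\rangle_{L^2}=0 .$$

Each $\eta_j\sigma$ is coclosed, and hence orthogonal to $S^*q$. Lemma 5.2 and (6.1) give $\|\mathfrak e\|\le C\|\psi_\xi\|_3\|q\|_6\le Cr^{-4/15}\|S^*q\|$. It follows that

$$\|S^*q\|\le Cr^{-4/15}|\mu| . \tag{6.2}$$

*Step 3: The derivative of $\mathsf W$.* Let $\partial_i$ denote differentiation in $\xi_i$. By (4.1),

$$\partial_i\mathsf W=-\big\langle S^*q+\mu_j\eta_j\sigma,\ (h_i\sigma+\partial_ib,\ \partial_ic,\ \partial_ip)\big\rangle_{L^2}.$$

Differentiate the two constraints in (4.1). The result is that $\langle\partial_ib,\eta_j\sigma\rangle_{L^2}=0$, and that $S(\partial_ib,\partial_ic)=-(\partial_iS)(b,c)$ is pointwise at most $C|b|$. So (6.1) and (6.2) give

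$$|\partial_i\mathsf W+\mu_i|\le C\|S^*q\|+C\|q\|\|b\|\le Cr^{-4/15}|\mu| .$$

At a critical point of $\mathsf W$, this forces $\mu=0$, and then $q=0$. Thus $\mathcal G=0$, and $(A_r,a_r)=(A_\xi+b,a+c)$ solves (1.2) by Section 4a. Finally, $\|a-r\nu\sigma\|\le C$ by the construction in Section 3, and $\|c\|\le Cr^{-3/10}$. ∎

### b) Proofs of Theorem 1 and Corollary 3

***Proof of Theorem 1.*** If $\nu$ has admissible values of $r$, then Proposition 6.1 shows that it is an $m$-limit on $P$. The general case follows from Lemma 2.2, since the set of $m$-limits is closed. Section 1b transfers the solutions to $S^1\times Y$. ∎

***Proof of Corollary 3.*** By the deformation theorem, the space of pairs consisting of a metric and a nondegenerate form is covered by open charts $\mathcal U\times\mathcal K$. Here $\mathcal U$ is an open set of metrics and $\mathcal K$ is an open set of cohomology classes. The space is second countable, so countably many charts suffice.

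The transverse forms are open in each chart. They are also dense, because J. Chen proves that a nondegenerate form can be made transverse by an arbitrarily small change of metric [Ch]. (His Theorem 1.1 records that the ordinary zeros become isolated; the proof in his Section 3 obtains this from transversality.)

By the Kuratowski–Ulam theorem, for all metrics outside a meager set, the transverse forms are dense in that metric's slice of every chart. Now apply Theorem 1 and the closedness of the set of $m$-limits. ∎

### c) Proof of Theorem 2

Write $X=T^2\times\Sigma$. Choose a linear Riemannian submersion $T^2\to S^1$, and let $dx_0,dt$ be a parallel orthonormal coframe with $dt$ pulled back from $S^1$. Give $X$ its Kähler structure, with Kähler form $\omega_X$.

Let $(Z,\mathcal I,\nu)$ be a $\mathbb Z/2$ harmonic self-dual 2-form. Write $\nu=f\omega_X+\mathrm{Re}\,\Theta$ with $\Theta$ of type $(2,0)$. The Laplacian preserves this decomposition, so $f$ is harmonic and $f^2$ is subharmonic on $X\setminus Z$. By the maximum principle, $f$ is parallel, and $f=0$ if $Z\ne\emptyset$. Hence $\Theta$ is holomorphic on $X\setminus Z$. By Radó's theorem, $\Theta^2$ extends to a holomorphic section of $K_X^2$. Such a section has the form $(dx_0+i\,dt)^2\otimes\mathfrak q$, with $\mathfrak q$ a holomorphic quadratic differential on $\Sigma$.

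*The case $f=0$.* Here $\nu$ is, up to a constant factor, the form that Section 1b associates to the 1-form $\mathrm{Re}\sqrt{\mathfrak q}$ on $S^1\times\Sigma$. If $\mathfrak q$ has simple zeros, then this 1-form is nondegenerate and has no ordinary zeros. Theorem 1 applies to it on the product bundle, and the solutions pull back to the product $SU(2)$ bundle on $X$. Differentials with simple zeros are dense, and $\nu\otimes\nu$ depends continuously on $\mathfrak q$. So every non-zero $\mathfrak q$ gives an $m$-limit.

*The case $f\ne0$.* Here $Z=\emptyset$ and $f$ trivializes $\mathcal I$, so $\nu$ is an ordinary harmonic form. Reducible solutions of the kind studied in [T1] suffice. The intersection form of $X$ is indefinite and has a rational null vector, so rational lines are dense in its null cone. There are therefore integral classes $\mathsf c_n$ with $\mathsf c_n^2=0$ whose self-dual parts diverge and converge in direction to $\nu$.

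Let $L_n$ be a line bundle with first Chern class $\mathsf c_n$ and a connection with harmonic curvature. The bundle $L_n\oplus L_n^{-1}$ has $c_2=0$, so it is the product bundle. Its induced connection $A_n$ and $\omega_n=F_{A_n}^+/m$ solve (1.1), and their renormalized limit is $\nu$. ∎

## Appendix

This appendix proves Lemma 4.2. Both inequalities are scale invariant, so take $\delta=1$. Write $(A,a)$ for the model (3.1) and $\mathcal A=A+ia$, which is a flat connection. At infinity, $(A,a)$ differs from the abelian pair $(A_\flat,\varpi_1\sigma)$ by exponentially small terms. Fix a large radius $R_0$.

*Part 1: The inequality for $\phi''$.* Write $\phi''=(u_t\,dt,v)$. By (4.3), $\mathfrak D\phi''=\pm i\,\overline{*d_{\mathcal A}u_t}+d_{\mathcal A}v$, and the two terms are $L^2$ orthogonal because $\mathcal A$ is flat. Since $d_A^*a=0$, integration by parts gives

$$\|\mathfrak D\phi''\|^2=\|\nabla_A\phi''\|^2+\|[a,\phi'']\|^2 .$$

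On each circle of radius $s\ge R_0$, the neutral part is controlled by (2.2) and the charged part by $[a,\cdot\,]$. So the right side bounds a constant multiple of $\int_{s\ge R_0}s^{-2}|\phi''|^2$. The Poincaré inequality for $|\phi''|$ on the disk of radius $2R_0$ supplies the rest.

*Part 2: The inequality for $\phi'$ near infinity.* Now $\phi'=u=u_1d\zeta+u_2d\bar\zeta$, and $|\mathfrak Du|^2=|d_{\mathcal A}u|^2+|d^*_{\mathcal A}u|^2$. Suppose that $u$ is supported where $s\ge R_0$. The exponentially small terms can be absorbed, so it suffices to treat the abelian pair, whose operator preserves the neutral and charged parts.

On the neutral part, the operator consists of Cauchy–Riemann operators acting on antiperiodic functions. On a Fourier mode with radial profile $h$, these act as $h'-nh/s$ with $n\in\frac12+\mathbb Z$. The substitution $h=s^{\beta-1}k(\ln s)$ shows that

$$\int|h'-nh/s|^2s^{2-2\beta}\,s\,ds\ \ge\ (n+1-\beta)^2\int|h|^2s^{-2\beta}\,s\,ds ,$$

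and $|n+1-\beta|\ge\frac12-\beta>0$.

On the charged part, the Weitzenböck formula gives $\|\mathfrak Du\|^2\ge\int(s-Cs^{-1/2})|u|^2$. Applied to $s^{1-\beta}u$, this yields a stronger bound than is required.

*Part 3: Reduction to a vanishing statement.* By Part 2 and a cut-off, every compactly supported $u$ obeys

$$\|\varrho^{-\beta}u\|\le C\|\varrho^{1-\beta}\mathfrak Du\|+C\|u\|_{L^2(s<2R_0)} .$$

If the lemma were false, then ellipticity and Rellich's theorem would produce a non-zero $u$ with $\mathfrak Du=0$ and $\varrho^{-\beta}u\in L^2$.

*Part 4: No such $u$ exists.* The computation parallels [T3, (5.9)–(5.12)]. Write $a=\varphi\,d\zeta+\bar\varphi\,d\bar\zeta$. Then $\nabla_{\bar\zeta}\varphi=0$, the section $\varphi$ is orthogonal to the parallel section $e_3$, and $|\varphi|^2=\frac14s\cosh2w$ lies between $C^{-1}\varrho$ and $C\varrho$. The equation $\mathfrak Du=0$ reads

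$$\nabla_{\bar\zeta}u_1=i[\varphi,u_2],\qquad\nabla_\zeta u_2=i[\bar\varphi,u_1].$$

This splits into two systems. In the first, $u_1$ is orthogonal to $e_3$ and $u_2$ is a multiple of $e_3$. The second is obtained from the first by interchanging $u_1$ with $u_2$, $\varphi$ with $\bar\varphi$, and $\zeta$ with $\bar\zeta$. So it is enough to treat the first.

The complex bilinear product $\varphi\cdot u_1$ is an entire function, and $\int\varrho^{-1-2\beta}|\varphi\cdot u_1|^2$ is finite. Since $1+2\beta<2$, this function vanishes. Hence $u_1=k[\varphi,e_3]$ for a smooth function $k$. The first equation gives $u_2=-i(\partial_{\bar\zeta}k)e_3$, and the second then gives

$$\partial_\zeta\partial_{\bar\zeta}k=|\varphi|^2k .$$

So $|k|^2$ is subharmonic. It is also integrable, because $|k|\le C\varrho^{-1/2}|u|$. Therefore $k=0$, and so $u=0$. ∎
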